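# Near-linear half-integral Erdős–Pósa bounds for odd cycles and group-labelled graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reed proved in 1999 that every graph has either $k$ odd cycles using each vertex at most twice, or $f(k)$ vertices meeting all odd cycles. We prove this with $f(k)=k(\log k)^{O(1)}$, which is optimal up to the exponent of the logarithm. The same bound holds for cycles that are non-null in each of two arbitrary group labellings, the setting of the half-integral theorem of Huynh, Joos and Wollan. For non-null $S$–$T$ paths we prove the bound $4k-4$ for every group, answering two questions of Chekan et al.

## 1. Introduction

Graphs are finite, "disjoint" means vertex-disjoint, and logarithms are to base 2. For a group $\Gamma$, a *$\Gamma$-labelling* $\lambda$ of a graph assigns an element of $\Gamma$ to each orientation of each edge, with opposite orientations receiving inverse elements. The *value* $\lambda(P)$ of a walk $P$ is the product of its labels in order. The walk is *non-null* if its value is not $1$. For a cycle, this does not depend on the starting point or direction.

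A *half-integral packing* is a family of subgraphs such that every vertex lies in at most two of them. As in [1], a subgraph may occur twice. Forbidding this changes the maximum size by a factor of at most two.

### Previous results

Erdős and Pósa [8] proved that every graph has $k$ disjoint cycles or $O(k\log k)$ vertices meeting all cycles. The same bound holds for cycles through a prescribed vertex set [15]. For odd cycles no such duality holds in general, although a linear one holds in planar graphs [9].

Reed [16] showed that the duality for odd cycles holds for half-integral packings. Kakimura and Kawarabayashi [11] extended this to odd cycles through a prescribed set. Huynh, Joos and Wollan [10] generalised both results to cycles that are non-null in each of two group labellings; see also [13] for one labelling.

These half-integral theorems are proved through large walls. Forcing a wall of order $k$ requires treewidth $\Omega(k^2\log k)$ [18], so improving the grid theorem cannot make those arguments near-linear. To our knowledge, no subquadratic bound was known even for odd cycles.

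Chekan et al. [1] proved the half-integral property for non-null $S$–$T$ paths, that is, paths with one end in $S$ and the other in $T$. They need $\Gamma$ to be finite, and their bound depends on $\Gamma$ and is not shown to be computable. They asked for an explicit bound, and whether the dependence on $\Gamma$ can be removed.

### New results

**Theorem 1.** *There are absolute constants $C,c$ with the following property. Let $\lambda_1,\lambda_2$ be labellings of a graph $G$ by arbitrary groups $\Gamma_1,\Gamma_2$, and let $k\ge2$. Then $G$ has either a half-integral packing of $k$ cycles that are non-null under both labellings, or a set of at most $Ck(\log k)^c$ vertices meeting all such cycles.*

**Corollary 2.** *The same statement holds for each of the following families:*

- *odd cycles;*
- *odd cycles meeting a prescribed vertex set;*
- *cycles meeting each of two prescribed vertex sets;*
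- *non-null cycles in one group labelling;*
- *non-contractible cycles of a graph embedded in any surface.*

*Proof.* One labelling is the case $\lambda_1=\lambda_2$. Parity is encoded by $\mathbb Z_2$, and contractibility by the fundamental group of the surface. To encode meeting a set $S$, give the edges incident with $S$ distinct basis vectors of $\mathbb Z_2^{E(G)}$, and give all other edges zero. ∎

**Theorem 3.** *Let $G$ be labelled by an arbitrary group, let $S,T\subseteq V(G)$, and let $k\ge1$. Then $G$ has either a half-integral packing of $k$ non-null $S$–$T$ paths, or a set of at most $4k-4$ vertices meeting all such paths.*

Both bounds are close to optimal. The probabilistic construction of Erdős [7] gives $N$-vertex graphs of girth $\Omega(\log N)$ and independence number at most $N/4$. Meeting their odd cycles takes at least $N/2$ vertices, while a half-integral packing has $O(N/\log N)$ cycles. So Theorem 1 needs $c\ge1$, even for odd cycles. Odd paths in $K_{k-1}$ with $S=T=V(K_{k-1})$ show that the bound in Theorem 3 must be at least $k-2$.

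Our exponent $c$ is large, and we do not determine whether $c=1$ suffices. We also leave open the conjecture in [1] about directed graphs.

### Method

For Theorem 1, we reduce to the case where a minimum hitting set is highly connected. We then find a path-of-sets system of Chekuri and Chuzhoy [2] that is well connected to this set. Inside it we build three expanders with the cut-matching game, as is done for routing and sparsification in [3, 6].

For each labelling, either the system already supplies many short non-null cycles, or most of the middle expander has a potential. In the second case, the minimality of the hitting set supplies many disjoint paths violating that potential. We attach these paths to the system while keeping everything a union of two families of disjoint paths. The two outer expanders then assemble 2-connected subgraphs, each containing a required cycle.

## 2. Preliminaries

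*Switching* by $\sigma:V(G)\to\Gamma$ replaces $\lambda(u,v)$ by $\sigma(u)\lambda(u,v)\sigma(v)^{-1}$. It preserves the set of non-null cycles, and it can make all labels on any given forest equal to $1$.

A graph is *balanced* if it has no non-null cycle. Switching on a spanning forest gives two standard facts:

- A balanced graph has a *potential*: a map $\sigma$ such that every walk from $u$ to $v$ has value $\sigma(u)^{-1}\sigma(v)$. In particular, its closed walks are null.
- In a connected unbalanced graph, every spanning tree has a non-null fundamental cycle.

We also use two observations. The first is the tripod argument of [1].

**(O1)** Let $P$ be a non-null path with ends $a,b$. Let $L$ be a path from $v\in V(P)$ to $z$ that meets $P$ only in $v$. Since $\lambda(aPv)\ne\lambda(bPv)$, one of the paths $aPvLz$ and $bPvLz$ is non-null.

**(O2)** Suppose two disjoint paths join a non-null cycle to vertices $u$ and $v$. Then the union contains two paths from $u$ to $v$ with different values, obtained by going around the cycle in the two directions.

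An *$A$-path* has distinct ends in $A$ and no internal vertex in $A$. Every non-null path with both ends in $A$ contains a non-null $A$-path.

**Theorem A** (Chudnovsky, Geelen, Gerards, Goddyn, Lohman and Seymour [5]). *For any group labelling, if there are at most $p$ disjoint non-null $A$-paths, then some set of at most $2p$ vertices meets every non-null path with both ends in $A$.*

Given $\sigma:A\to\Gamma$, a path $P$ from $a\in A$ to $b\in A$ *violates* $\sigma$ if $\lambda(P)\ne\sigma(a)^{-1}\sigma(b)$. This means that $P$ is non-null after switching by any extension of $\sigma$. Hence Theorem A and the next lemma also apply to paths violating $\sigma$. The lemma is a standard rerouting argument.

**Lemma 4.** *Let $\mathcal F$ be a family of disjoint connected subgraphs, each containing exactly one vertex of $A$, called its root. If there are $q$ disjoint non-null $A$-paths, they can be chosen so that every member of $\mathcal F$ they meet has its root among their $2q$ ends.*

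*Proof.* Choose the paths with as few edges outside $\bigcup\mathcal F$ as possible. Suppose they meet $F\in\mathcal F$, whose root $z$ is not one of their ends. Then $z$ lies on none of them. Follow a path $L$ in $F$ from $z$ until it first meets a chosen path $P$, at $v$. The ends $a,b$ of $P$ are not in $F$.

By (O1), we may assume that $aPvLz$ is non-null. It is an $A$-path disjoint from the other chosen paths, so it can replace $P$. The discarded part $vPb$ has an edge with exactly one end in $F$, and this edge lies in no member of $\mathcal F$. This contradicts minimality. ∎

**Lemma 5.** *A 2-connected graph that is unbalanced under each of $\lambda_1,\lambda_2$ has a cycle that is non-null under both.*

*Proof.* Take a $\lambda_1$-non-null cycle $C$. We may assume it is $\lambda_2$-null. In an open ear decomposition starting with $C$, let $H$ be the last $\lambda_2$-balanced graph, and let $P$ be the next ear, with ends $u,v$.

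All paths from $u$ to $v$ in $H$ have the same $\lambda_2$-value. Since $H\cup P$ is $\lambda_2$-unbalanced, each of them forms a $\lambda_2$-non-null cycle with $P$. As $H$ is 2-connected and contains $C$, (O2) gives two such paths with different $\lambda_1$-values. One of them forms a $\lambda_1$-non-null cycle with $P$. ∎

Finally, we need two classical facts about matroids [14]. For $T\subseteq V(G)$, the sets $I\subseteq V(G)$ joined to $T$ by $|I|$ disjoint paths are the independent sets of a matroid $M(G,T)$. By Menger's theorem, the rank $\operatorname{rk}(U)$ is the minimum size of a set meeting all $U$–$T$ paths. Rado's theorem says that a family of sets in a matroid has an independent transversal if and only if, for every $p$, the union of any $p$ of them has rank at least $p$.

## 3. Non-null $S$–$T$ paths

Call a family of disjoint subgraphs *linked to $T$* if their vertex sets have an independent transversal in $M(G,T)$.

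**Lemma 6.** *Let $\mathcal F$ be a family of nonempty subgraphs of $G$, no $k$ disjoint members of which are linked to $T$. Then there is a vertex set $Y$ with $|Y|<k$ such that the union of the components of $G-Y$ meeting $T$ contains at most $k-1-|Y|$ disjoint members of $\mathcal F$.*

*Proof.* Write $M=M(G,T)$. Call a linked family $\mathcal J$ of disjoint members *tight* if $\operatorname{rk}(V(\mathcal J))=|\mathcal J|$. The empty family is tight. Choose a largest tight family $\mathcal J$, of size $m<k$, and let $B$ be the closure of $V(\mathcal J)$ in $M$. Some set $Y$ of size $m$ meets all $B$–$T$ paths. The union $U$ of the components of $G-Y$ meeting $T$ is disjoint from $B$.

Suppose $U$ contains $k-m$ disjoint members. They have no independent transversal in $M/B$, since otherwise they would extend $\mathcal J$ to a linked family of size $k$. By Rado's theorem, they have a minimal subfamily $\mathcal K$ whose union has rank less than $|\mathcal K|$ in $M/B$. As $B$ is closed, $M/B$ has no loops, so $|\mathcal K|\ge2$.

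Remove one member of $\mathcal K$ to obtain $\mathcal K'\neq\emptyset$. By minimality and Rado's theorem, $\mathcal K'$ has an independent transversal in $M/B$. Its union has rank at most $|\mathcal K|-1=|\mathcal K'|$ there. Thus $\mathcal J\cup\mathcal K'$ is tight, a contradiction. ∎

**Proof of Theorem 3.** Suppose the packing does not exist. Let $\mathcal F_S$ consist of the non-null paths with one end in $S$ and the other in $S\cup T$. Define $\mathcal F_T$ symmetrically.

If $P\in\mathcal F_S$ and $L$ is a path from $P$ to $T$, then $P\cup L$ contains a non-null $S$–$T$ path. Indeed, either $P$ is one, or both its ends are in $S$ and (O1) applies after shortening $L$. So $k$ disjoint members of $\mathcal F_S$ linked to $T$ would give a half-integral packing of size $k$.

Apply Lemma 6 to $(\mathcal F_S,T)$ and to $(\mathcal F_T,S)$, obtaining $Y_1$ and $Y_2$. Let $G_0$ be the union of the components of $G-(Y_1\cup Y_2)$ that meet both $S$ and $T$. Every non-null $(S\cup T)$-path belongs to $\mathcal F_S\cup\mathcal F_T$, so $G_0$ has at most
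$$p=2k-2-|Y_1|-|Y_2|$$
disjoint ones. Theorem A gives a set $Y_3$ of at most $2p$ vertices meeting all non-null $S$–$T$ paths in $G_0$. Then $Y_1\cup Y_2\cup Y_3$ meets all such paths in $G$, and its size is at most $4k-4$. ∎

## 4. Minimum hitting sets

We now turn to Theorem 1. Call a cycle *valid* if it is non-null under both labellings. A *hitting set* is a vertex set meeting all valid cycles. Let $\tau(G)$ be the minimum size of a hitting set, and $\nu(G)$ the maximum size of a half-integral packing of valid cycles.

We may assume that $G$ is simple. Subdividing each edge twice, with the old label on one new edge and $1$ on the other two, changes neither parameter.

A *separation* is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its *order* is $|A\cap B|$. It *splits* $X$ if each of $A,B$ contains at least $|X|/3$ vertices of $X$.

A set $W$ is *well-linked* if any two subsets of $W$ of the same size $p$ are joined by $p$ disjoint paths. In that case every separation satisfies
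$$\min(|W\cap A|,|W\cap B|)\le|A\cap B|.$$
Subsets of well-linked sets are well-linked.

**Lemma 7.** *Suppose no separation of $G$ of order less than $s$ splits $X$. Then $G$ has an induced subgraph $G'$ containing $X$, of treewidth at least $s-1$, in which every well-linked set $W$ is joined to $X$ by at least $|W|/3$ disjoint paths.*

*Proof.* Let $G'$ be a minimal induced subgraph containing $X$ in which no separation of order less than $s$ splits $X$. In a graph of treewidth $d$, every vertex set is split by a separation of order at most $d+1$ [17]. Hence $G'$ has treewidth at least $s-1$.

Suppose that a well-linked set $W$ of $G'$ violates the conclusion. By Menger's theorem, $G'$ has a separation $(A,B)$ with
$$X\subseteq B,\qquad |A\cap B|<|W|/3,\qquad |W\cap B|<|W|/3.$$
Choose one with $|B|$ maximum, and pick $v\in W\setminus B$. By minimality, $G'-v$ has a separation of order less than $s$ that splits $X$. Adding $v$ to both sides gives a separation $(C,D)$ of $G'$, of order at most $s$, that splits $X$.

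Since $X\subseteq B$, the separation $(B\cap C,A\cup D)$ also splits $X$, so its order is at least $s$. Its order and that of $(A\cap D,B\cup C)$ sum to $|A\cap B|+|C\cap D|$. Therefore $(A\cap D,B\cup C)$ has order less than $|W|/3$.

As $v\in C\setminus B$, the maximality of $B$ gives $|W\cap(B\cup C)|\ge|W|/3$. Well-linkedness now yields $|W\cap A\cap D|<|W|/3$. Symmetrically, $|W\cap A\cap C|<|W|/3$. But $B$, $A\cap C$ and $A\cap D$ cover $W$, a contradiction. ∎

**Lemma 8.** *Let $X$ be a minimum hitting set, and let $A$ be joined to $X$ by $p$ disjoint paths. For each $i\in\{1,2\}$ and each $\sigma:A\to\Gamma_i$, there are at least $p/4-\nu(G)/2$ disjoint $A$-paths that violate $\sigma$ under $\lambda_i$.*

*Proof.* Let $q$ be the maximum number of such paths. By Theorem A, a set $Y$ of at most $2q$ vertices meets all paths violating $\sigma$. By (O2), each valid cycle of $G-Y$ has rank at most one in $M(G-Y,A\setminus Y)$.

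If such a cycle has rank one, each of its vertices has a path to $A$ in $G-Y$, so all its vertices lie in one parallel class of this matroid. Cycles in different classes are disjoint. Hence at most $\nu(G)$ classes contain a valid cycle, and each class can be separated from $A$ by one vertex.

Add these vertices to $Y$ to obtain $Y'$, with $|Y'|\le2q+\nu(G)$. The union $U$ of the components of $G-Y'$ meeting $A$ contains no valid cycle. Thus $(X\setminus U)\cup Y'$ is a hitting set, and so $|X\cap U|\le|Y'|$. Every $A$–$X$ path meets $Y'\cup(X\cap U)$. Therefore $p\le2|Y'|\le4q+2\nu(G)$. ∎

## 5. Path-of-sets systems and expanders

A *strong path-of-sets system* of width $w$ and length $\ell$ consists of:

- disjoint vertex sets $V_1,\dots,V_\ell$, called *clusters*, each inducing a connected graph;
- for each $j$, disjoint sets $A_j,B_j\subseteq V_j$ of size $w$, each well-linked in $G[V_j]$, such that any $p$ vertices of $A_j$ are joined to any $p$ vertices of $B_j$ by $p$ disjoint paths in $G[V_j]$;
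- for each $j<\ell$, a set of $w$ *connecting paths* from $B_j$ to $A_{j+1}$. All connecting paths of the system are pairwise disjoint and have no internal vertex in a cluster.

**Theorem B** (Chekuri and Chuzhoy [2]; see also [3]). *There is a constant $c_0$ such that, for integers $w,\ell\ge3$ and $s\ge2$ with $w(\ell\log s)^{c_0}\le s$, every graph of treewidth at least $s$ has a strong path-of-sets system of width $w$ and length $\ell$.*

A multigraph has *expansion at least $h$* if every set $U$ of at most half its vertices has at least $h|U|$ edges leaving it. The next statement is the existence form of the cut-matching game.

**Theorem C** (Khandekar, Rao and Vazirani [12]). *For even $w$ there is $r=r(w)=O(\log^2w)$ with the following property. Suppose that, for each $j\in[r]$ and each bisection of $[w]$, a perfect matching across that bisection is specified. Then one can choose a bisection for each $j$ so that the multigraph formed by the $r$ resulting matchings has expansion at least $1/2$.*

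We need the following form of the standard pruning property of expanders.

**Lemma 9.** *There is an integer $K=O(\log^3w)$, with $K\ge100$, such that the following holds. Let $E$ be a multigraph on $[w]$ with maximum degree at most $r$ and expansion at least $1/2$. For all $Z,Z'\subseteq[w]$ of size at most $w/K^2$, there are induced subgraphs $E(Z)\supseteq E(Z,Z')$, the first depending only on $Z$, such that:*

1. *$E(Z)$ avoids $Z$ and misses at most $K|Z|$ vertices of $E$;*
2. *$E(Z,Z')$ avoids $Z'$ and misses at most $K|Z'|$ vertices of $E(Z)$;*
3. *in each of these graphs, any two vertices are joined by a path with at most $K$ vertices.*

*Proof.* Consider any $N$-vertex multigraph with maximum degree at most $r$ and expansion at least $h$, where $0<h\le1$. Let $|Z|<hN/(10r)$, and delete $Z$. While the current graph has a set $U$ of at most half its vertices with fewer than $h|U|/2$ edges leaving it, delete $U$.

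At any stage, let $P$ be the union of the deleted sets $U$. At most $r|Z|+h|P|/2$ edges of the original graph leave $P$. Hence $|P|\le N/2$ implies $|P|\le2r|Z|/h$.

If $|P|$ ever exceeded $N/2$, then at the first such step we would have $|P|\le N/2+r|Z|/h$. Expansion of the complement of $P$ would give
$$hN/2-r|Z|\le hN/4+3r|Z|/2,$$
contrary to the bound on $|Z|$. So the process deletes at most $3r|Z|/h$ vertices in total, and leaves a graph of expansion at least $h/2$.

For $K\ge100r$, we can apply this first to $E$ and $Z$ with $h=1/2$, and then to the resulting graph and its vertices in $Z'$ with $h=1/4$. This gives (1) and (2). In both resulting graphs, balls grow by a factor of at least $1+1/(8r)$ per step until they contain more than half the vertices. Their diameters are therefore $O(r\log w)$, which gives (3). ∎

## 6. Constructing the packing

**Proposition 10.** *There are constants $s_0$ and $c_1\ge1$ such that the following holds for all integers $s\ge s_0$. If $X$ is a minimum hitting set of $G$ and no separation of order less than $s$ splits $X$, then $\nu(G)\ge s/(\log s)^{c_1}$.*

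The proof occupies this section.

### 6.1 Rails and links

Let $G'$ be given by Lemma 7. By Theorem B, $G'$ has a strong path-of-sets system of even width $w$ and length $3r+4$, where $r=r(w)$ and $s/(\log s)^{O(1)}\le w\le s$. Take $K$ from Lemma 9. It suffices to prove
$$\nu(G)\ge \frac{w}{2K^{18}}. \tag{1}$$
We may assume $\nu(G)\le w/24$. For $s_0$ large we also have $w\ge K^{14}$.

Concatenate the connecting paths with $w$ disjoint $A_j$–$B_j$ paths in each cluster. This gives disjoint paths $H_1,\dots,H_w$, called *rails*. The rail $H_x$ meets $V_j$ in a subpath from $a_x^j\in A_j$ to $b_x^j\in B_j$. Switch both labellings so that every rail edge has label $1$.

Let $G_L$ consist of the first $r$ clusters and the connecting paths between them. Define $G_R$ in the same way from the last $r$ clusters. The other $r+4$ clusters are the *middle* clusters. Let $H_x^0$ be the subpath of $H_x$ from $b_x^r$ to $a_x^{2r+5}$. It meets $G_L$ only in its first vertex and $G_R$ only in its last.

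A *link* in $V_j$ between distinct indices $x,y\in[w]$ is a path in $G[V_j]$ from $a_x^j$ to $a_y^j$. We also regard it as an edge $xy$ on $[w]$, labelled by the values of that path.

Since $A_j$ is well-linked, every bisection of $[w]$ can be matched by disjoint links in $V_j$. Apply Theorem C three times, using one cluster for each matching. We obtain multigraphs $E_L,E_0,E_R$ on $[w]$, each of maximum degree at most $r$ and expansion at least $1/2$. They use, respectively, the first $r$ clusters, the next $r$ clusters and the last $r$ clusters. All their links are pairwise disjoint. The four clusters $V_{2r+1},\dots,V_{2r+4}$ contain none of these links.

### 6.2 Assembling valid cycles

A *two-layer system* $\mathcal L$ consists of two families of paths of $G$, where the paths within each family are pairwise disjoint. Each path is assigned a nonempty set of *owners* in $[w]$. A rail $H_x$ is always owned by $x$, and a link by its two indices.

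For $J\subseteq[w]$, let $\mathcal L[J]$ be the union of the paths all of whose owners lie in $J$. For pairwise disjoint sets $J$, the graphs $\mathcal L[J]$ form a half-integral packing.

To *attach* a path to a graph means to add a path whose two ends are distinct and already in the graph. The path may also meet the graph elsewhere. Attaching a path preserves 2-connectivity.

A set $J\subseteq[w]$ is an *$i$-witness* for $\mathcal L$ if $2\le|J|\le2K$ and $\mathcal L[J]$ has a $\lambda_i$-unbalanced subgraph obtained from $\bigcup_{x\in J}H_x^0$ by successively attaching paths.

For example, consider a $\lambda_i$-non-null cycle on $[w]$, with at most $2K$ vertices, whose edges are links in middle clusters. Two parallel links count as a cycle. Its vertex set $J$ is an $i$-witness, provided its links and rails belong to $\mathcal L$. Indeed, joining consecutive links along the paths $H_x^0$ gives a closed walk in $G$ with the same value.

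For $D\subseteq[w]$ with $|D|\le w/K^2$, let $D^*$ be the set of indices missing from at least one of $E_L(D)$ and $E_R(D)$. Then $D\subseteq D^*$ and $|D^*|\le2K|D|$.

**Lemma 11.** *Let $|D|,t\le w/K^2$. Suppose $\mathcal L$ contains all links of $E_L$ and $E_R$, and all rails $H_x$ with $x\notin D$. Suppose also that, for each $i\in\{1,2\}$ and each $Z\subseteq[w]$ with $|Z|\le t$, some $i$-witness avoids $D^*\cup Z$. Then $\nu(G)\ge t/K^4$.*

*Proof.* Let $U\subseteq[w]$ with $|U|\le t/(2K)$. We find a set $J'$ disjoint from $U$, with $|J'|\le8K^2$, such that $\mathcal L[J']$ contains a valid cycle. Repeating this, with $U$ the union of the previously chosen sets, gives at least $t/(16K^3)\ge t/K^4$ disjoint sets $J'$ and proves the lemma.

Let $Z$ consist of the vertices removed in passing from $E_L(D)$ to $E_L(D,U)$ or from $E_R(D)$ to $E_R(D,U)$. Then $|Z|\le2K|U|\le t$. Let $J$ be the union of a 1-witness and a 2-witness avoiding $D^*\cup Z$. Thus $2\le|J|\le4K$, and $J$ lies in both $E_L(D,U)$ and $E_R(D,U)$.

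By Lemma 9(3), each of these two graphs has a connected subgraph containing $J$ with at most $4K^2$ vertices. Let $J'$ be the union of their vertex sets. It avoids $D\cup U$.

The graph $\mathcal L[J']$ contains a connected subgraph of $G_L$ containing the first vertices of all $H_x^0$ with $x\in J$. It also contains a connected subgraph of $G_R$ containing their last vertices. Hence, for distinct $x,y\in J$, it has a cycle containing $H_x^0\cup H_y^0$. Fix $x$ and take the union of these cycles over $y$. This graph is 2-connected and contains $H_y^0$ for every $y\in J$.

Now attach the paths of both witnesses. The result is a 2-connected subgraph of $\mathcal L[J']$ that is unbalanced under both labellings. By Lemma 5, it contains a valid cycle. ∎

### 6.3 Many witnesses or a potential

**Lemma 12.** *Let $i\in\{1,2\}$, $j\in\{2r+2,2r+4\}$ and $1\le t\le w/K^8$. At least one of the following holds.*

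- ***Rich case.*** *There is a family $\mathcal R$ of disjoint links in $V_j$ such that, whenever $|Z|\le t$, the multigraph $(E_0+\mathcal R)-Z$ has a $\lambda_i$-non-null cycle with at most $2K$ vertices.*
- ***Clean case.*** *There are sets $Z_i\subseteq[w]$ and $Y_i\subseteq V_j$, with $|Z_i|\le Kt$ and $|Y_i|\le K^3t$, and a map $\sigma_i:[w]\setminus Z_i\to\Gamma_i$, with the following property. For $x,y\notin Z_i$, every link from $x$ to $y$ that belongs to $E_0$ or lies in $V_j\setminus Y_i$ has $\lambda_i$-value $\sigma_i(x)^{-1}\sigma_i(y)$.*

*Proof.* Suppose $E_0(Z)$ is $\lambda_i$-unbalanced whenever $|Z|\le t$. A breadth-first search tree of $E_0(Z)$ then has a non-null fundamental cycle with at most $2K$ vertices. So the rich case holds with $\mathcal R=\emptyset$.

Otherwise, some such $E_0(Z)$ is balanced. Let $Z_i$ be the set of indices it misses, and let $\sigma_i$ be a potential for it. Take a largest family $\mathcal R$ of disjoint links in $V_j$ that join indices outside $Z_i$ and violate $\sigma_i$. If $|\mathcal R|\le2K^2t$, then Theorem A in $G[V_j]$ gives a set $Y_i$ of size at most $4K^2t$, and the clean case holds.

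Suppose $|\mathcal R|>2K^2t$, and let $Z$ be any set of at most $t$ indices. The graph $E_0(Z\cup Z_i)$ misses at most $K(K+1)t\le2K^2t$ indices. Since $\mathcal R$ is a matching on $[w]$, one of its links has both indices in this graph. Join them there by a path with at most $K$ vertices. The path agrees with $\sigma_i$ and the link violates it, so they form a non-null cycle avoiding $Z$. This is the rich case. ∎

Put
$$t_2=\lfloor w/K^{14}\rfloor,\qquad t_1=K^6t_2\le w/K^8.$$
We now choose a set $I$ of clean labellings, together with values of $j$ and $t$. First apply Lemma 12 to both labellings with $(j,t)=(2r+2,t_1)$.

- If both are clean, keep these values of $j,t$ and set $I=\{1,2\}$.
- Otherwise, by symmetry, $\lambda_1$ is rich. Retain its links $\mathcal R$, and apply Lemma 12 to $\lambda_2$ with $(j,t)=(2r+4,t_2)$. If it is clean, keep these values and set $I=\{2\}$.

In the one remaining case, $\lambda_2$ is rich in the second application. Take the rails as the first layer. Take the links of $E_L,E_0,E_R$ and of the two families $\mathcal R$ as the second. Lemma 11 with $D=\emptyset$ gives $\nu(G)\ge t_2/K^4$, which proves (1).

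We may therefore assume that $I,j,t$ have been chosen. No retained link, and no link of the three expanders, lies in $V_{j-1}\cup V_j$.

### 6.4 Witnesses for the clean labellings

Write $a_x=a_x^j$, and put
$$Z_0=\bigcup_{i\in I}Z_i,\qquad A=\{a_x:x\notin Z_0\},\qquad q=2K^3t.$$
For $i\in I$, regard $\sigma_i$ as a map on $A$.

The set $A$ is well-linked in $G'$ and has at least $w/2$ vertices. By Lemma 7, it is joined to $X$ by at least $w/6$ disjoint paths. By Lemma 8, for each $i\in I$ the graph $G$ has at least
$$w/24-\nu(G)/2\ge w/48\ge3q$$
disjoint $A$-paths violating $\sigma_i$.

**The first layer.** For one $i\in I$, choose $3q$ such paths by Lemma 4, taking $\mathcal F$ to be the rails $H_x$ with $x\notin Z_0$.

If $I$ has a second element, use Lemma 4 again to choose $q$ paths for it. This time $\mathcal F$ consists of those rails just considered that avoid the first $3q$ paths, together with the two subpaths obtained from each of the $3q$ paths by deleting an edge. These subgraphs are disjoint, and each contains exactly one vertex of $A$. The new paths meet at most $2q$ of the old ones.

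Thus we can retain a family $\mathcal Q_i$ of $q$ paths violating $\sigma_i$ for each $i\in I$, with all retained paths pairwise disjoint. Let $D$ consist of $Z_0$ and the indices of the ends of all chosen paths, whether retained or not. Then
$$|D|\le2Kt+8q\le K^4t,\qquad |D^*|\le2K^5t\le w/K^2.$$
By Lemma 4, every rail $H_x$ with $x\notin D$ avoids all chosen paths. These rails and the paths of the families $\mathcal Q_i$ form the first layer.

**The second layer.** We must connect the ends of the retained paths to surviving rails. Let $D_0$ be the set of indices of these ends, so $|D_0|\le4q\le w/2$. The graph $E_0(D^*)$ has at least $w/2$ vertices. Choose a set $D'$ of $|D_0|$ of them.

Since $A_j$ is well-linked, $G[V_j]$ has disjoint paths $P_x^+$ from $a_x$ to $a_{x^+}$ for $x\in D_0$, where $x\mapsto x^+$ is a bijection from $D_0$ to $D'$. Since $B_{j-1}$ is well-linked, $G[V_{j-1}]$ has disjoint paths $P_x^-$ from $b_x^{j-1}$ to $b_{x^-}^{j-1}$, where $x\mapsto x^-$ is another such bijection.

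Let $N_x$ be the path formed by $P_x^-$, the connecting path from $b_x^{j-1}$ to $a_x$, and $P_x^+$. It passes through $a_x$, and its two distinct ends lie on $H^0_{x^-}$ and $H^0_{x^+}$.

The second layer consists of the paths $N_x$, the links of $E_L,E_0,E_R$, and the retained links $\mathcal R$, if any. These paths are pairwise disjoint, because none of the links lies in $V_{j-1}\cup V_j$.

For $Q\in\mathcal Q_i$ with ends $a_x,a_y$, give each of $Q,N_x,N_y$ the owners $x^+,x^-,y^+,y^-$. This defines a two-layer system $\mathcal L$.

**Checking the hypothesis of Lemma 11.** Let $Z\subseteq[w]$ with $|Z|\le t$.

Suppose first that $i\notin I$. Then $t=t_2$, and $\lambda_i$ is rich with parameter $t_1$. Since $|D^*\cup Z|\le(2K^5+1)t_2\le t_1$, the rich case gives an $i$-witness avoiding $D^*\cup Z$.

Now let $i\in I$. Discard a path $Q\in\mathcal Q_i$, with ends $a_x,a_y$, if $P_x^+\cup P_y^+$ meets $Y_i$. This discards at most $K^3t$ paths. Also discard $Q$ if one of its owners is missing from $E_0(D^*,Z)$. All owners lie in $E_0(D^*)$, and each index owns at most two paths of $\mathcal Q_i$, so this discards at most $2Kt$ more. Since $q>K^3t+2Kt$, some path $Q$ remains. Let its ends be $a_x,a_y$.

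Take a path $R$ from $y^+$ to $x^+$ in $E_0(D^*,Z)$ with at most $K$ vertices, and put $J=V(R)\cup\{x^-,y^-\}$. This set avoids $D^*\cup Z$, and $2\le|J|\le2K$. Starting from $\bigcup_{z\in J}H_z^0$, attach the links of $R$, then $N_x$ and $N_y$, and finally $Q$. The result is a subgraph of $\mathcal L[J]$.

This subgraph contains a walk from $a_y$ to $a_x$ that follows $P_y^+$, then the links of $R$ joined along rails, and then $P_x^+$ backwards. All indices involved lie outside $Z_i$, and $P_x^+,P_y^+$ avoid $Y_i$. By the clean case, the walk has value $\sigma_i(y)^{-1}\sigma_i(x)$. Since $Q$ violates $\sigma_i$, this walk and $Q$ form a $\lambda_i$-non-null closed walk. Hence $J$ is an $i$-witness.

Lemma 11 now gives $\nu(G)\ge t/K^4\ge t_2/K^4$. This proves (1) and Proposition 10. ∎

## 7. Proof of Theorem 1

We finish with a standard induction over separations; compare [4]. Put $c=c_1+1$, let $n_0$ be a sufficiently large constant, and set $\delta=1/n_0$. We prove by induction on $n=\tau(G)\ge2$ that
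$$\nu(G)\ge\frac{\delta n}{(\log n)^c}. \tag{2}$$
For $n\le n_0$, this follows from $\nu(G)\ge1$.

Let $n>n_0$, let $X$ be a minimum hitting set, and put $s=\lceil n/(10\log n)\rceil$. If no separation of order less than $s$ splits $X$, then Proposition 10 gives (2).

Otherwise, let $(A,B)$ be such a separation, and put $n_1=\tau(G-A)$ and $n_2=\tau(G-B)$. The sets $X\setminus A$ and $X\setminus B$ show that $n_1,n_2\le2n/3$. Hitting sets of these two graphs, together with $A\cap B$, form a hitting set of $G$. Therefore
$$n_1+n_2\ge n\left(1-\frac1{10\log n}\right).$$
In particular, $n_1,n_2\ge2$. Since $\log(3/2)>1/2$ and $c\ge1$, we also have
$$\bigl(\log(2n/3)\bigr)^c\le(\log n)^c\left(1-\frac1{2\log n}\right).$$
The graphs $G-A$ and $G-B$ are disjoint, so induction gives
$$\nu(G)\ge\frac{\delta(n_1+n_2)}{(\log(2n/3))^c}\ge\frac{\delta n}{(\log n)^c}.$$
This proves (2).

Finally, suppose $\nu(G)<k$ and $n=\tau(G)\ge2$. Then (2) gives $\log n=O(\log k)$, and hence $n=O(k(\log k)^c)$. ∎
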